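# Open braids and the faces of rotation sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two orbits of a torus homeomorphism with different rotation vectors form a braid that never closes, yet has a finite crossing number. We use this number to study segments in the boundary of a rotation set.

The paper contains (1) a monotonicity theorem for the crossing numbers of extremal orbits; (2) a proof of the remaining case of the Franks–Misiurewicz conjecture: a segment of rational slope without rational points is not a rotation set, and is not even contained in the boundary of one; (3) a classification of polygons: a convex polygon is a rotation set if and only if each side lies on a rational line or has a rational endpoint; and (4) a forcing theorem for periodic points of area-preserving torus maps.

*AMS Subject Class:* 37E30, 37E45, 37A05.

## 1. Motivation

A forcing theory on a surface starts from a few known orbits and asks what their braiding implies about the others. Van den Berg, Ghrist, Vandervorst and Wójcik [BGVW] built such a theory for area-preserving disc maps. Its basic tool is the crossing number of a braid, written as a winding number, and its first applications recover periodic points from differences of rotation numbers. The known orbits there are periodic. The same is true in the forcing theorem of Llibre and MacKay [LM] on the torus.

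The most persistent questions about the torus concern dynamics with no periodic orbit to start from. Misiurewicz and Ziemian [MZ] attached a compact convex *rotation set* to each lift of a torus homeomorphism homotopic to the identity. Which sets occur? In 1990 Franks and Misiurewicz [FM] conjectured that three kinds of segment do not:

1. segments of irrational slope with a rational point in their interior;
2. segments of rational slope with no rational point;
3. segments of irrational slope with no rational point.

Le Calvez and Tal [LT] proved the first assertion. Avila gave a counterexample to the third, as reported in [LT]. To our knowledge the second has remained open. It is known for skew products over irrational rotations (Herman [H]), for topological extensions of irrational rotations (Koropecki, Passeggi and Sambarino [KPS]), and for minimal homeomorphisms (Kocsard [Ko], together with [KPS]). Passeggi and Sambarino [PS] showed that a counterexample would need unbounded deviations. Among sets with interior, Kwapisz realized all polygons with rational vertices [Kw1] and one kind of nonpolygonal set [Kw2].

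We prove the second assertion for all homeomorphisms, and we determine which polygons are rotation sets. From [BGVW] we take the idea of organizing a forcing argument around crossing numbers, but we replace the periodic skeleton by typical orbits of invariant measures. No Floer theory is needed, and no smoothness or area preservation is assumed.

Take two ergodic measures whose rotation vectors are the endpoints of a boundary segment. We show that their typical orbits travel in ordered lanes, labelled by real numbers, and that the crossing number of two orbits records which lane lies to the right. Crossing numbers are stable under small displacements. The two measures therefore cannot both spread over the lanes like Lebesgue measure. In each case that we exclude, arithmetic forces them to do so.

## 2. Statement of results

### 2.1. Background and notation

Let $\mathcal G$ be the group of homeomorphisms of $\mathbb R^2$ that commute with the translations in $\mathbb Z^2$. These are the lifts of torus homeomorphisms homotopic to the identity. The *rotation set* $\rho(f)$ of $f\in\mathcal G$ is the set of all limits of sequences
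$$\frac{f^{n_i}(z_i)-z_i}{n_i},\qquad z_i\in\mathbb R^2,\quad n_i\to\infty .$$
For $v\in\mathbb R^2$ put
$$X_v=\{z : f^n(z)/n\to v \text{ as } n\to\pm\infty\}.$$
A *measure of velocity $v$* is a nonzero locally finite measure on $\mathbb R^2$ that is invariant under $f$ and $\mathbb Z^2$ and is carried by $X_v$. We call it *ergodic* if the finite measure it induces on the torus is ergodic. By [MZ], the set $\rho(f)$ is compact and convex, and each extreme point is the mean displacement of an ergodic probability measure. By Birkhoff's theorem, each extreme point is thus the velocity of an ergodic measure.

A point is *rational* if it lies in $\mathbb Q^2$, and *irrational* otherwise. A line is *rational* if it contains two rational points. A *face* of $\rho(f)$ is a segment $I=[a,b]$, $a\ne b$, with
$$I=\rho(f)\cap\ell,\qquad \ell=\{\langle\nu,\cdot\rangle=\alpha\},\qquad \rho(f)\subset\{\langle\nu,\cdot\rangle\le\alpha\},$$
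for some $\nu\neq0$ and $\alpha\in\mathbb R$. If $\rho(f)$ is a segment, it is its own face. We label the endpoints so that $\det(\nu,b-a)>0$. Thus $b-a$ points upward when $\nu$ points to the right.

The group $\Lambda=\mathbb Z\times\mathbb Z^2$ acts on the plane. For $g=(n,k)$ we write
$$g\cdot z=f^n(z)+k,\qquad n(g)=n,\qquad s(g)=n\alpha+\langle\nu,k\rangle .$$
We call $s(g)$ the *shift* of $g$. The line $\ell$ is rational exactly when $s(\Lambda)$ is discrete.

### 2.2. Result 1: Monotonicity

Join the identity to $f$ by a path $f_t$ in $\mathcal G$, and extend it to $t\in\mathbb R$ by $f_{t+1}=f_t\circ f$. For $x\in X_b$ and $y\in X_a$, the *relative path*
$$d(t)=f_t(x)-f_t(y)=t(b-a)+o(|t|)$$
avoids $\mathbb Z^2$. Its total winding about the origin, measured in turns, is a number $W(x,y)\in\frac12+\mathbb Z$. The *crossing number* of the pair is the integer
$$\operatorname{Cross}(x,y)=W(x,y)+\tfrac12 .$$
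It equals $1$ if $x$ simply passes $y$ on the right, and $0$ if $x$ simply passes $y$ on the left.

**Theorem 2.1 (Monotonicity Theorem).** *Let $[a,b]$ be a face of $\rho(f)$, and let $\mu_a,\mu_b$ be ergodic measures of velocities $a,b$. There are measurable functions $\theta_a,\theta_b:\mathbb R^2\to\mathbb R$ such that, for $v\in\{a,b\}$ and $g\in\Lambda$,*
$$\theta_v(g\cdot z)=\theta_v(z)+s(g)\quad\text{for $\mu_v$-almost every } z,$$
*and such that, for $\mu_b\times\mu_a$-almost every $(x,y)$,*
$$\operatorname{Cross}(x,y)=\begin{cases}1&\text{if }\theta_b(x)>\theta_a(y),\\ 0&\text{if }\theta_b(x)<\theta_a(y).\end{cases}$$

The proof occupies Sections 4–6.

### 2.3. Result 2: The Franks–Misiurewicz conjecture

**Theorem 2.2 (Face Theorem).** *Let $I$ be a face of the rotation set of $f\in\mathcal G$. If the line through $I$ has rational slope or contains a rational point, then $I$ contains a rational point.*

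When $\rho(f)=I$ has rational slope, this is assertion 2 of Section 1. Le Calvez and Tal proved that the frontier of a rotation set contains no segment of irrational slope with a rational point in its interior [LT, Theorem C]. Together the two theorems give the following.

**Corollary 2.3.** *Every face of a rotation set, and in particular every rotation set that is a nondegenerate segment, is of one of three types:*

- *(A) it lies on a rational line;*
- *(B) it has irrational slope and a rational endpoint;*
- *(C) it lies on a line of irrational slope that has no rational point.*

The conjecture allows types (A) and (B). Hence every counterexample to it, including Avila's, has type (C).

### 2.4. Result 3: Polygons

A *polygon* here is a compact convex polygon with nonempty interior.

**Theorem 2.4 (Polygon Theorem).** *A polygon is the rotation set of some $f\in\mathcal G$ if and only if each of its sides lies on a rational line or has a rational endpoint. In that case $f$ can be chosen bi-Lipschitz.*

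**Example 2.5.** The triangle with vertices $(0,0)$, $(1,0)$, $(\sqrt2,\sqrt3)$ is a rotation set. The triangle with vertices $(0,0)$, $(\sqrt2,0)$, $(0,\sqrt3)$ is not, and neither is the rectangle $[0,\sqrt2]\times[0,1]$. A polygon whose sides all have rational slope is a rotation set exactly when its vertices are rational.

### 2.5. Result 4: Forcing

**Theorem 2.6 (Forcing Theorem).** *Let $f\in\mathcal G$ preserve area. Suppose that $\rho(f)$ contains two distinct points, and that the line through them has rational slope or contains a rational point. Then the torus homeomorphism induced by $f$ has a periodic point.*

## 3. Background: isotopies and winding numbers

We use the Schoenflies theorem and the fact that homotopic homeomorphisms of the torus, or of the closed annulus relative to its boundary, are isotopic [E]. In particular, $\mathcal G$ is path connected.

**Lemma 3.1.** *Let $G\in\mathcal G$ and $x-y\notin\mathbb Z^2$.*

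*(i) All paths $G_t$ in $\mathcal G$ from the identity to $G$ give relative paths $G_t(x)-G_t(y)$ that are homotopic in $\mathbb R^2\setminus\mathbb Z^2$, with endpoints fixed.*

*(ii) If $G$ maps the line $\{z_1=c\}$ onto $\{z_1=c'\}$, then $G_t$ can be chosen to map it onto $\{z_1=(1-t)c+tc'\}$.*

*Proof.* (i) Let $G_t$ be a loop based at the identity. The maps $z\mapsto G_t(y+z)-G_t(y)$ induce a loop of homeomorphisms of the punctured torus $\mathbb T^2\setminus\{0\}$. The track of $x-y$ under this loop is central in the fundamental group. That group is free of rank two, so the track is contractible, and so is its lift.

(ii) After composing with translations we may assume $c=c'=0$. Write $G(0,z_2)=(0,\varphi(z_2))$. Linear interpolation joins the map $(z_1,z_2)\mapsto(z_1,\varphi(z_2))$ to the identity, so we may assume that $G$ fixes the lines $\{z_1\in\mathbb Z\}$ pointwise. The induced map of $[0,1]\times\mathbb R/\mathbb Z$ then has a lift fixing both boundary lines. It is therefore isotopic to the identity relative to the boundary. $\square$

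Fix a face as in Section 2.1, and let $x\in X_b$ and $y\in X_a$. Replacing $(x,y)$ by $(g\cdot x,g\cdot y)$ only shifts the time parameter of the relative path. Hence
$$\operatorname{Cross}(g\cdot x,g\cdot y)=\operatorname{Cross}(x,y).\tag{3.1}$$
If $\langle\nu,e\rangle>0$, then $\operatorname{Cross}(x,y)$ is the signed number of times that $d$ crosses the ray $\mathbb R_+e$. Counterclockwise crossings count positively.

**Lemma 3.2.** *If $s(h)>0$, then $W(x,(jh)\cdot y)=\mp\frac12$ for all sufficiently large $\pm j$. With the opposite labelling, $\det(\nu,b-a)<0$, the two signs are exchanged.*

*Proof.* Write $h=(n,k)$. The relative path is
$$f_t(x)-f_{t+jn}(y)-jk=t(b-a)-j(na+k)+o(|t|+|j|).$$
The vectors $b-a$ and $na+k$ are independent, because $\langle\nu,na+k\rangle=s(h)>0$. For large $|j|$ the error is therefore smaller than the main term for every $t$. So the winding equals that of the straight line $t\mapsto t(b-a)-j(na+k)$. $\square$

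## 4. Crossing numbers and a priori estimates

We first show that the relative path of two nearly extremal points is homotopically simple. We then show that it cannot be simple if it often passes lattice points in the wrong order.

### 4.1. An upper bound

Let $p:\mathbb R^2\to\mathbb R$ be linear with $p(\mathbb Z^2)=\mathbb Z$. A path in $\mathbb R^2\setminus\mathbb Z^2$ is *$p$-narrow* if it lies in a strip $\{c-1<p<c+1\}$ with $c\in\mathbb Z$.

**Lemma 4.1.** *Let $G\in\mathcal G$ and $x-y\notin\mathbb Z^2$. Put $\delta=p\circ G-p$ and $M=\max\delta$. The relative path of $x,y$ under $G$ is homotopic in $\mathbb R^2\setminus\mathbb Z^2$, with endpoints fixed, to a concatenation of at most*
$$(M-\delta(x))+(M-\delta(y))+4$$
*$p$-narrow paths.*

The underlying idea, that width in a cyclic cover controls chains of disjoint curves or surfaces, appears in [Ka] and [BHMMW]. The count of narrow pieces is related to the trees of [KLS]. Here we need a bound that does not involve $\min\delta$, and we obtain it from a monotone chain.

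*Proof.* After conjugating by $\mathrm{SL}(2,\mathbb Z)$ we may assume $p(z)=z_1$. We work in the annulus $\mathbb A=\mathbb R\times\mathbb R/\mathbb Z$ and write $e_1=(1,0)$.

*Step 1: a chain of loops.* Put $S=M-\min\delta$. Choose an integer $Q\ge\max(1,2S)$ and put $\eta=1/(8Q)$. For $0\le j\le Q$ define
$$\psi_j=\max\{p\circ G-M,\ p-jS/Q\}-2j\eta .$$
These functions on $\mathbb A$ satisfy $\psi_j(z+e_1)=\psi_j(z)+1$, and
$$\psi_0=p,\qquad \psi_Q=p\circ G-M-\tfrac14,\qquad 2\eta\le\psi_j-\psi_{j+1}\le1-2\eta .$$

Choose essential simple loops $\gamma_j\subset\{|\psi_j|<\eta\}$ that avoid all integer translates of $x$ and $y$. For $j=0$ and $j=Q$, take a level set of $\psi_j$. For the other $j$, take a generic regular level of a smooth approximation of $\psi_j$. This level separates the two ends of $\mathbb A$, so it has an essential component.

The set $\{\psi_j>\eta\}$ is the union of two connected neighbourhoods of the right end, and it misses $\gamma_j$. It therefore lies to the right of $\gamma_j$. The inequalities above give
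$$\gamma_{j+1}\subset\{\psi_j>\eta\},\qquad \gamma_j+e_1\subset\{\psi_{j+1}>\eta\}.$$
So $\gamma_j$, $\gamma_{j+1}$, $\gamma_j+e_1$ are disjoint and occur in this order from left to right.

*Step 2: counting.* For $z\in\{x,y\}$, let $i_j(z)$ be the integer $i$ for which $z$ lies between $\gamma_j+ie_1$ and $\gamma_j+(i+1)e_1$. It is nonincreasing in $j$. The formulas for $\psi_0$ and $\psi_Q$ give
$$i_0(z)-i_Q(z)\le M-\delta(z)+\tfrac32 .$$
Hence the sequence $c_j=i_j(x)-i_j(y)$ changes value at most $2M-\delta(x)-\delta(y)+3$ times.

*Step 3: the isotopy.* Regard each $\gamma_j$ as a line in the plane. For $0\le j<Q$ there is $\Psi_j\in\mathcal G$ that sends $\gamma_j$ to $\{z_1=0\}$ and $\gamma_{j+1}$ to $\{z_1=\frac12\}$. To construct it, straighten the two annuli into which these loops cut the torus, and correct the action on homology by a linear vertical shear.

Put $\Psi_{-1}=\mathrm{id}$ and $\Psi_Q=G$. For $0\le j\le Q$, both $\Psi_{j-1}$ and $\Psi_j$ send $\gamma_j$ to a vertical line. By Lemma 3.1(ii), they are joined by a path in $\mathcal G$ along which the image of $\gamma_j$ is always a vertical line. Along this path, the images of $x$ and $y$ stay in the unit strips numbered $i_j(x)$ and $i_j(y)$ from that line. Their difference therefore stays in $\{c_j-1<p<c_j+1\}$.

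Concatenate these paths and merge consecutive pieces with the same $c_j$. Step 2 and Lemma 3.1(i) finish the proof. $\square$

### 4.2. A lower bound

Fix $e\in\mathbb Z^2\setminus\{0\}$ and put $r(z)=\det(e,z)$. The lines parallel to $e$ through lattice points are the *rows*. A crossing of a row counts positively when $r$ increases.

A path $d:[0,N]\to\mathbb R^2\setminus\mathbb Z^2$ has an *inversion* at $k\in\mathbb Z^2$, with *window* $[t^-,t^+]\subset(0,N)$, if:

- $r\circ d<r(k)$ on $[0,t^-]$, and $r\circ d>r(k)$ on $[t^+,N]$;
- the signed number of crossings of the ray $k+\mathbb R_+e$ is not $1$;
- the signed number of crossings of the ray $k+e+\mathbb R_+e$ is not $0$.

**Lemma 4.2.** *Suppose that $d$ has $L$ inversions with pairwise disjoint windows, and that $p(e)>0$. Then any concatenation $d'$ of $p$-narrow paths that is homotopic to $d$ has more than $L$ pieces.*

*Proof.* The hypotheses survive small perturbations, so we may assume that $d$ and $d'$ are transverse to the rows and have endpoints off the rows. Lattice points cut each row into *gaps*. A path spells a word whose letters are the gaps it crosses, with signs. The space $\mathbb R^2\setminus\mathbb Z^2$ is homotopy equivalent to the graph with one vertex for each strip between consecutive rows and one edge for each gap. Hence the words of $d$ and $d'$ have the same reduced form $w$.

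Number the inversions $k_1,\dots,k_L$ in the order of their windows. The path $d$ meets the row of $k_i$ only during the $i$-th window, and its signed number of crossings of this row is $1$. Let $w_i$ be the shortest consecutive subword of $w$ that contains all letters of $w$ from this row. Reduction preserves the order of the surviving letters, so the $w_i$ are disjoint.

The word of $d'$ is obtained from $w$ by inserting words that reduce to the empty word. So $d'$ has subpaths $d'_i$, on disjoint parameter intervals, whose words reduce to the $w_i$. Each gap in the row of $k_i$ has the same signed number of crossings for $d'_i$ as for $d$.

Suppose that $d_i'$ lies in $\{c-1<p<c+1\}$ with $c\in\mathbb Z$. Since $p(k_i)<p(k_i+e)$ are integers, either $p(k_i)\le c-1$ or $p(k_i+e)\ge c+1$. In the first case, all crossings of the row by $d_i'$ lie on $k_i+\mathbb R_+e$, so the signed count on that ray is $1$. In the second case, none lies on $k_i+e+\mathbb R_+e$, so the signed count on that ray is $0$. Both contradict the definition of an inversion.

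Thus no $d_i'$ is narrow, and each contains a junction of the concatenation. $\square$

### 4.3. Typical extremal pairs have no inversions

**Proposition 4.3.** *Let $[a,b]$ be a face of $\rho(f)$. Let $\mu_a,\mu_b$ be measures of velocities $a,b$, not necessarily ergodic. If $e\in\mathbb Z^2$ and $\langle\nu,e\rangle>0$, then for $\mu_b\times\mu_a$-almost every $(x,y)$,*
$$\operatorname{Cross}(x,y)=1\quad\text{or}\quad\operatorname{Cross}(x,y+e)=0 .$$

*Proof.* Suppose not. Since $r(b-a)>0$, we have $r(d(t))\to\pm\infty$ as $t\to\pm\infty$. So for some $R$ there is a set of pairs of positive measure for which both equalities fail and $\pm r(d(t))>0$ whenever $\pm t\ge R$. Let $E$ be its projection to $\mathbb T^2\times\mathbb T^2$.

By Birkhoff's theorem for $f\times f$, there are $x\in X_b$ and $y\in X_a$ whose projected orbit visits $E$ with positive frequency. A visit at time $n$, with $R<n<N-R$, gives an inversion of $d|_{[0,N]}$ with window $[n-R,n+R]$. Hence there is $\kappa>0$ such that, for all large $N$, the path $d|_{[0,N]}$ has at least $\kappa N$ inversions with disjoint windows.

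Let $\varepsilon>0$. There are a primitive vector $m\in\mathbb Z^2$ and $\lambda>0$ with
$$|m-\lambda\nu|<\varepsilon,\qquad \langle m,e\rangle>0 .$$
This is clear if $\nu$ has rational direction. Otherwise, use the continued fraction convergents of its slope. Put $p=\langle m,\cdot\rangle$. For $v\in\rho(f)$ and $v_0\in\{a,b\}$,
$$p(v-v_0)\le\lambda\langle\nu,v-v_0\rangle+\varepsilon|v-v_0|\le\varepsilon\operatorname{diam}\rho(f).$$

Apply Lemma 4.1 to $G=f^N$. The definition of the rotation set gives $M\le N\max_{\rho(f)}p+o(N)$. Also $\delta(x)=Np(b)+o(N)$ and $\delta(y)=Np(a)+o(N)$. Lemmas 4.1 and 4.2 now give
$$\kappa N\le2\varepsilon N\operatorname{diam}\rho(f)+o(N).$$
Since $\kappa$ does not depend on $\varepsilon$, this is a contradiction. $\square$

## 5. Invariance under a change of lattice

Proposition 4.3 compares $y$ with its integer translates. To compare $y$ with other points of its orbit, we let another rank two subgroup of $\Lambda$ play the role of $\mathbb Z^2$. This device, and the projective transformation of rotation sets that comes with it, are due to Kwapisz [Kw3]. We include the argument and show that crossing numbers are unchanged.

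For $v\in\mathbb R^2$ put $\hat v=(1,-v)\in\Lambda\otimes\mathbb R$. Homomorphisms on $\Lambda$ are extended linearly. In particular, $s(\hat v)=\alpha-\langle\nu,v\rangle$.

**Proposition 5.1.** *Let $[a,b]$ be a face of $\rho(f)$. Let $n':\Lambda\to\mathbb Z$ be a surjective homomorphism with $n'(\hat v)>0$ for all $v\in\rho(f)$. Then there are an orientation-preserving homeomorphism $\Phi$ of $\mathbb R^2$, a map $F\in\mathcal G$, and an isomorphism $(n',k'):\Lambda\to\mathbb Z\times\mathbb Z^2$ such that*
$$\Phi(g\cdot z)=F^{n'(g)}(\Phi z)+k'(g).$$
*Put $v'=-k'(\hat v)/n'(\hat v)$, and define $\alpha',\nu'$ by $s=\alpha'n'+\langle\nu',k'\rangle$. Then:*

*(i) $\rho(F)=\{v':v\in\rho(f)\}$, and $[a',b']$ is a face of $\rho(F)$ with data $\nu',\alpha'$.*

*(ii) For $v\in\rho(f)$, the map $\Phi$ sends the set $X_v$ of $f$ into the set $X_{v'}$ of $F$.*

*(iii) $\det(\nu',b'-a')>0$, and $\operatorname{Cross}_F(\Phi x,\Phi y)=\operatorname{Cross}_f(x,y)$ for $x\in X_b$ and $y\in X_a$.*

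*Proof.* Call a sequence $g_i\to\infty$ in $\Lambda$ *returning* if there is a bounded sequence $z_i$ for which $g_i\cdot z_i$ is bounded. For such a sequence $|n(g_i)|\to\infty$, and every limit point of $g_i/n(g_i)$ has the form $\hat v$ with $v\in\rho(f)$. Every $v\in\rho(f)$ arises in this way.

It follows that $\ker n'\cong\mathbb Z^2$ contains no returning sequence. So this group acts properly discontinuously. It acts freely because it is torsion free. The quotient is an orientable surface with fundamental group $\mathbb Z^2$, hence a torus. Thus some homeomorphism $\Phi$ conjugates the action of $\ker n'$ to that of the integer translations. Composing with a coordinate reflection if necessary, we may assume that $\Phi$ preserves orientation. Let $F$ be the conjugate by $\Phi$ of an element with $n'=1$. This defines $k'$.

(i) The returning sequences are the same for the two conjugate actions, which gives the formula for $\rho(F)$. The map $v\mapsto v'$ is injective and sends segments of $\rho(f)$ to segments. Moreover,
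$$\alpha'-\langle\nu',v'\rangle=s(\hat v)/n'(\hat v)\ge0,$$
with equality exactly on $[a,b]$. Finally $\nu'\neq0$, since $s$ is nonzero and vanishes at $\hat a$.

(ii) Let $z\in X_v$. For $j\in\mathbb Z$, choose $g_j$ with $n'(g_j)=j$ and $\Phi(g_j\cdot z)\in[0,1]^2$. Then $g_j\cdot z$ is bounded, so $g_j/n(g_j)\to\hat v$ as $j\to\pm\infty$. Therefore
$$k'(g_j)/j\to-v',\qquad n(g_j)/j\to1/n'(\hat v)>0 .\tag{5.1}$$
The first limit says that $F^j(\Phi z)/j\to v'$.

(iii) The space of ordered pairs of distinct points in the plane is homotopy equivalent to a circle. Since $\Phi$ preserves orientation, this space carries a continuous real function $A_\Phi$ with
$$A_\Phi(x,y)\equiv\arg(\Phi x-\Phi y)-\arg(x-y)\pmod 1 .$$
Let $A_n(x,y)$ be the change of $\arg(f_tx-f_ty)$ as $t$ runs from $0$ to $n$. Define $A'_n$ in the same way from any isotopy for $F$. For each $g\in\Lambda$,
$$A'_{n'(g)}(\Phi x,\Phi y)-A_{n(g)}(x,y)=A_\Phi(g\cdot x,g\cdot y)-A_\Phi(x,y)+c(g),\tag{5.2}$$
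where $c(g)$ is an integer. By continuity, $c(g)$ does not depend on $(x,y)$.

Let $x\in X_b$ and $y\in X_a$, and let $g_j$ be the sequence from (ii) for $z=y$. Subtract (5.2) for $g_{-j}$ from (5.2) for $g_j$, and let $j\to+\infty$. By (5.1),
$$W_F(\Phi x,\Phi y)-W_f(x,y)=\lim_{j\to+\infty}\bigl[A_\Phi(g_j\cdot x,g_j\cdot y)-A_\Phi(g_{-j}\cdot x,g_{-j}\cdot y)+c(g_j)-c(g_{-j})\bigr].$$
The same formula, with the same $g_j$, holds when $y$ is replaced by $h\cdot y$ for a fixed $h\in\Lambda$.

As $j\to\pm\infty$, the points $g_j\cdot y$ and $g_j\cdot(h\cdot y)$ stay in a fixed disc, while $g_j\cdot x$ and $\Phi(g_j\cdot x)$ tend to infinity. The oscillation of $A_\Phi(g_j\cdot x,\cdot)$ on that disc therefore tends to zero. Consequently
$$W_F(\Phi x,\Phi(h\cdot y))-W_f(x,h\cdot y)$$
is independent of $h$.

Now let $h$ run through large positive and large negative multiples of an element with positive shift. Apply Lemma 3.2 to both $f$ and $F$. The difference above can be constant only if $\det(\nu',b'-a')>0$, and in that case it is zero. $\square$

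## 6. Proof of the Monotonicity Theorem

Let $\mu_a,\mu_b$ be as in Theorem 2.1.

**Lemma 6.1.** *Let $h\in\Lambda$ satisfy $n(h)\le0$ and $s(h)>0$. For $\mu_b\times\mu_a$-almost every $(x,y)$,*
$$\operatorname{Cross}(x,y)=1\quad\text{or}\quad\operatorname{Cross}(x,h\cdot y)=0 .$$

*Proof.* The real linear form $s(h)\,n-n(h)\,s$ vanishes on $h$. It is at least $s(h)$ on the compact set $\{\hat v:v\in\rho(f)\}$. Approximate it by a rational form that vanishes on $h$, and rescale. This gives a homomorphism $n'$ as in Proposition 5.1 with $n'(h)=0$.

The conjugacy $\Phi$ turns $h$ into the translation by $e=k'(h)$, and $\langle\nu',e\rangle=s(h)>0$. Apply Proposition 4.3 to $F$ and the measures $\Phi_*\mu_a,\Phi_*\mu_b$. Proposition 5.1(iii) transfers the conclusion to $f$. $\square$

*Proof of Theorem 2.1.* Since $\Lambda$ is countable, there is a set of pairs of full measure, invariant under $\Lambda\times\Lambda$, on which Lemma 6.1 holds for all $h$. On this set define the measurable function
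$$\tau(x,y)=\inf\{s(g):\ n(g)\ge0,\ \operatorname{Cross}(x,g\cdot y)\ne1\}.$$

If $n(g)\le0$ and $s(g)>\tau(x,y)$, then $\operatorname{Cross}(x,g\cdot y)=0$. To see this, choose $g'$ in the set defining $\tau$ with $s(g')<s(g)$, and apply Lemma 6.1 to $(x,g'\cdot y)$ with $h=g-g'$. This observation and Lemma 3.2, applied to integer translations, show that $\tau$ is finite. Taking $g=0$, we obtain
$$\operatorname{Cross}(x,y)=1\ \text{ if }\tau(x,y)>0,\qquad \operatorname{Cross}(x,y)=0\ \text{ if }\tau(x,y)<0 .\tag{6.1}$$

The definition of $\tau$ and (3.1) give, for $g\in\Lambda$ and $k\in\mathbb Z^2$,
$$\tau(g\cdot x,g\cdot y)=\tau(x,y),\qquad \tau(x,y+k)=\tau(x,y)-\langle\nu,k\rangle,\qquad \tau(x,fy)\ge\tau(x,y)-\alpha .$$

We claim that the last inequality is an equality almost everywhere. Fix a typical $x$. The functions
$$u(y)=\tau(x,y)+\langle\nu,y\rangle,\qquad \xi(y)=\langle\nu,fy-y\rangle-\alpha$$
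descend to the torus, and $\zeta=u\circ f-u-\xi\ge0$. The Birkhoff averages of $\xi$ tend to zero on $X_a$. The functions $(u\circ f^n-u)/n$ tend to zero in measure. So the Birkhoff averages of $\zeta$ tend to zero in measure. Since $\zeta\ge0$, the ergodic theorem applied to $\min(\zeta,1)$ gives $\zeta=0$ almost everywhere. This proves the claim.

It follows that, almost everywhere and for every $g\in\Lambda$,
$$\tau(x,g\cdot y)=\tau(x,y)-s(g),\qquad \tau(g\cdot x,y)=\tau(x,y)+s(g).\tag{6.2}$$

Choose a typical $x_0$ and put $\theta_a(y)=-\tau(x_0,y)$. For almost every $x$, the function $\tau(x,\cdot)+\theta_a$ is $\Lambda$-invariant. By ergodicity it is almost everywhere equal to a constant $\theta_b(x)$, which depends measurably on $x$. Thus
$$\tau(x,y)=\theta_b(x)-\theta_a(y)$$
almost everywhere. The theorem now follows from (6.1) and (6.2). $\square$

## 7. Faces without rational points

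### 7.1. Stability of the crossing number

Say that $\theta_v$ is *of Lebesgue type* if the measure $(\theta_v)_*\mu_v$ on $\mathbb R$ has the same null sets as Lebesgue measure.

**Proposition 7.1.** *The functions $\theta_a$ and $\theta_b$ of Theorem 2.1 are not both of Lebesgue type.*

*Proof.* Put $\beta_t(z)=\langle b-a,\ f_t(z)-t(a+b)/2\rangle$. For $R\in\mathbb N$ define
$$K_b^R=\{z:\ |z|\le R,\ \ \pm\beta_t(z)\ge1\text{ whenever }\pm t\ge R\},$$
$$K_a^R=\{z:\ |z|\le R,\ \ \pm\beta_t(z)\le-1\text{ whenever }\pm t\ge R\}.$$
These two sets are compact and disjoint. They increase with $R$, and $X_v\subset\bigcup_RK_v^R$ for $v\in\{a,b\}$.

For $(x,y)\in K^R_b\times K^R_a$, the relative path avoids the origin. It can meet the ray $\mathbb R_+\nu$ only at times in $(-R,R)$. Its signed number of crossings of this ray is therefore a locally constant function on the compact set $K^R_b\times K^R_a$. Hence $K^R_b\cap X_b$ and $K^R_a\cap X_a$ have finite Borel partitions such that $\operatorname{Cross}$ is constant on each product of two cells.

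Suppose that both functions are of Lebesgue type. The image under $\theta_v$ of the restriction of $\mu_v$ to $K^R_v$ has a density. As $R\to\infty$, the sets where this density is positive increase to almost all of $\mathbb R$. So for some $R$ there are cells $C_b$ and $C_a$ whose image densities are both positive on a set $T$ of positive Lebesgue measure.

Choose $c$ such that $T\cap(-\infty,c)$ and $T\cap(c,\infty)$ both have positive measure. Then each of the conditions
$$\theta_b(x)>c>\theta_a(y),\qquad \theta_b(x)<c<\theta_a(y)$$
holds on a subset of $C_b\times C_a$ of positive measure. By Theorem 2.1, $\operatorname{Cross}$ takes both values $1$ and $0$ on $C_b\times C_a$. This is a contradiction. $\square$

### 7.2. Proof of the Face Theorem

Suppose first that $\ell$ has rational slope and that $I$ has no rational point. Scale $\nu$ to be a primitive integer vector. Then $\alpha$ is irrational.

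For $v\in\{a,b\}$, the function $\theta_v\bmod1$ descends to the torus. It maps $f$ to the rotation by $\alpha$. This rotation is uniquely ergodic, so the image measure on $\mathbb R/\mathbb Z$ is a positive multiple of Lebesgue measure. Moreover, $(\theta_v)_*\mu_v$ is invariant under integer translations, because $\langle\nu,\mathbb Z^2\rangle=\mathbb Z$. So $\theta_v$ is of Lebesgue type for both endpoints, contradicting Proposition 7.1.

Now suppose that $\ell$ has irrational slope and contains a rational point $w\notin I$. Then $w\notin\rho(f)$, so some rational line through $w$ misses $\rho(f)$. Write this line as $\{v:n'(\hat v)=0\}$, with $n'$ as in Proposition 5.1.

A nonzero integer multiple $h$ of $\hat w$ lies in $\Lambda$ and satisfies $n'(h)=s(h)=0$. Hence $\nu'$ is orthogonal to the nonzero integer vector $k'(h)$, and the face $[a',b']$ of $\rho(F)$ has rational slope. By the first case, its line is rational. So $s(\Lambda)$ is discrete and $\ell$ is rational, which is a contradiction. This proves Theorem 2.2. $\square$

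*Proof of Theorem 2.6.* Franks proved that every rational point in the interior of $\rho(f)$ is the rotation vector of a periodic orbit [F1]. So we may assume that $\rho(f)$ is a nondegenerate segment. By Theorem 2.2 it contains a rational point. Franks also proved that, for an area-preserving map whose rotation set is a nondegenerate segment, every rational point of the segment is the rotation vector of a periodic orbit [F2]. $\square$

### 7.3. The Polygon Theorem: necessity

Let $\rho(f)$ be a polygon. Suppose that a side $[a,b]$ has two irrational endpoints and that its line $\ell$ is not rational. We show that $\theta_a$ is of Lebesgue type. The same argument applies to $\theta_b$, and this contradicts Proposition 7.1.

Let $\nu^*,\alpha^*$ be the data of the other side through $a$. Apply Theorem 2.1 to that side, using the same measure $\mu_a$, and call the resulting function $\theta_a^*$. Define $\Theta:\mathbb R^2\to\mathbb R^2$ by
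$$\langle\nu,\Theta\rangle=\theta_a,\qquad \langle\nu^*,\Theta\rangle=\theta^*_a .$$
Since $\langle\nu,a\rangle=\alpha$ and $\langle\nu^*,a\rangle=\alpha^*$, we have $\mu_a$-almost everywhere
$$\Theta(z+k)=\Theta(z)+k,\qquad \Theta(fz)=\Theta(z)+a .$$
So $\Theta_*\mu_a$ is the periodic lift of a finite measure on $\mathbb T^2$ that is invariant under translation by $a$. That measure is also invariant under the closure $H$ of $\mathbb Za$ in $\mathbb T^2$. Since $a$ is irrational, $H$ has positive dimension.

We claim that $H$ contains a one-parameter subgroup with a direction $u$ such that $\langle\nu,u\rangle\ne0$. This is clear if $H=\mathbb T^2$. Otherwise there is $k\in\mathbb Z^2\setminus\{0\}$ with $\langle k,a\rangle\in\mathbb Z$, and $H$ has direction $u\perp k$. If also $u\perp\nu$, then $\ell=\{\langle k,\cdot\rangle=\langle k,a\rangle\}$ is rational, contrary to assumption.

Thus $\Theta_*\mu_a$ is invariant under translations along $\mathbb Ru$. Consequently the null sets of $(\theta_a)_*\mu_a$ are invariant under all translations of $\mathbb R$. This measure has the same null sets as a nonzero finite measure, so by Fubini's theorem they are the Lebesgue null sets. $\square$

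## 8. Construction of polygonal rotation sets

We realize a polygon by a flow on $\mathbb T^3$. Each side gives a foliation that the flow crosses in one direction only, and each vertex gives a compact invariant set. The main task is to make these invariant sets disjoint. As in [Kw2], irrational vertices come from Denjoy-type minimal sets.

### 8.1. Thin laminations

**Lemma 8.1.** *Let $\sigma$ be a nonzero linear form on $\mathbb R^3$, and let $\varepsilon>0$. There is a $\mathbb Z^3$-invariant foliation of $\mathbb R^3$ by smooth entire graphs with the following properties.*

*(i) Its tangent plane field is Lipschitz and $O(\varepsilon)$-close to $\ker\sigma$. The oscillation of $\sigma$ on the leaves is uniformly bounded.*

*(ii) Each leaf is invariant under $\mathbb Z^3\cap\ker\sigma$.*

*(iii) There is a nonempty $\mathbb Z^3$-invariant union of leaves $\mathcal L$ such that, for each bounded set $B$, the set $\mathcal L\cap B$ lies within distance $\delta$ of $O(\log^2(1/\delta))$ leaves as $\delta\to0$.*

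*Proof.* After permuting coordinates, write $\ker\sigma$ as the graph of $\xi\mapsto\langle\omega,\xi\rangle$ over $\mathbb R^2$. Put
$$\phi(\xi)=\frac{\exp\bigl(-\varepsilon\sqrt{1+|\xi|^2}\bigr)}{\sum_{k\in\mathbb Z^2}\exp\bigl(-\varepsilon\sqrt{1+|\xi-k|^2}\bigr)} .$$
Then $\phi>0$ and $\sum_k\phi(\xi-k)=1$. Also $|\nabla\phi|\le2\varepsilon\phi$ and $|\nabla^2\phi|\le C\phi$.

For $c\in\mathbb R$ and $\lambda\in[0,1]$ define
$$u_{c,\lambda}(k)=(1-\lambda)\bigl(\lceil c+\langle\omega,k\rangle\rceil-1\bigr)+\lambda\lfloor c+\langle\omega,k\rangle\rfloor,\qquad k\in\mathbb Z^2 .$$
For any $u$ of this form, put
$$L_u(\xi)=\sum_k\phi(\xi-k)\bigl(u(k)+\langle\omega,\xi-k\rangle\bigr).$$
Since $|u_{c,\lambda}(k)-\langle\omega,k\rangle-c|\le1$, we have
$$|L_u(\xi)-\langle\omega,\xi\rangle-c|\le1,\qquad|\nabla L_u-\omega|\le2\varepsilon,\qquad|\nabla^2L_u|\le C .$$

The functions $u_{c,\lambda}$ are pointwise nondecreasing in the lexicographic order of $(c,\lambda)$. If $u\le u'$ and $u\neq u'$, then
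$$L_{u'}-L_u>0,\qquad|\nabla L_{u'}-\nabla L_u|\le2\varepsilon\,(L_{u'}-L_u).$$
For fixed $\xi$, the function $c\mapsto L_{u_{c,1}}(\xi)$ is nondecreasing and right continuous, with left limit $L_{u_{c,0}}(\xi)$. The parameter $\lambda$ fills its jumps. So the graphs of the $L_u$ foliate $\mathbb R^3$, and the displayed estimates give (i).

Translation by $(l,j)\in\mathbb Z^2\times\mathbb Z$ sends the leaf with parameters $(c,\lambda)$ to the leaf with parameters $(c+j-\langle\omega,l\rangle,\lambda)$. This gives invariance of the foliation and (ii).

Let $\mathcal L$ be the union of the leaves with $\lambda=1$. Those that meet $B$ have $c$ in a bounded interval. On this interval each $u_{c,1}(k)$ jumps a bounded number of times. Hence the restriction of $u_{c,1}$ to $\{|k|\le N\}$ takes $O(N^2)$ values. Two of these leaves with the same restriction are $O(e^{-\varepsilon N/2})$-close over the projection of $B$. Taking $N$ to be a suitable multiple of $\log(1/\delta)$ proves (iii). $\square$

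If $\ker\sigma$ is a rational plane, we use instead the foliation by parallel planes, with $\mathcal L=\ker\sigma+\mathbb Z^3$. It has the same three properties, and it is invariant under all translations.

### 8.2. The Polygon Theorem: sufficiency

Let $P$ be a polygon each of whose sides lies on a rational line or has a rational endpoint. Write $P=\bigcap_i\{\langle\nu_i,\cdot\rangle\le\alpha_i\}$, with one inequality for each side. In coordinates $(t,z)$ on $\mathbb R\times\mathbb R^2$, put
$$\sigma_i(t,z)=\langle\nu_i,z\rangle-\alpha_it .$$
Let $\mathcal F_i$ and $\mathcal L_i$ be the foliation and the union of leaves that Section 8.1 associates with $\sigma_i$, for a small $\varepsilon$. Coorient the leaves in the direction of increasing $\sigma_i$.

*Step 1: a field of polygons.* For $m\in\mathbb T^3$, let $P(m)$ be the set of vectors $w\in\mathbb R^2$ such that, for every $i$, the vector $(1,w)$ is tangent to $\mathcal F_i$ at $m$ or points to its negative side. For small $\varepsilon$, this is a polygon close to $P$ with the same combinatorics. Its vertex $Z_v(m)$ near a vertex $v$ of $P$ is a Lipschitz function of $m$.

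Let $i,j$ be the two sides at $v$. Each leaf of $\mathcal F_i$ meets each leaf of $\mathcal F_j$ uniformly transversally in a single curve, which is a graph over the $t$-axis. These curves are the orbits of $(1,Z_v)$. Both $\sigma_i$ and $\sigma_j$ are bounded along each of them, so each has the form
$$z(t)=tv+O(1).\tag{8.1}$$
Everything in this step remains true if the foliations are translated independently.

*Step 2: irrational vertices.* For an irrational vertex $v$, let $K_v\subset\mathbb T^3$ be the closure of the projection of $\mathcal L_i\cap\mathcal L_j$. This is a nonempty compact set, invariant under the flow of $(1,Z_v)$. By Lemma 8.1(iii) and transversality, it can be covered by $O(\delta^{-1}\log^4(1/\delta))$ balls of radius $\delta$. Its upper box dimension is therefore at most one.

For two distinct irrational vertices $v,w$, the difference set $K_v-K_w$ has upper box dimension at most two. It thus has measure zero in $\mathbb T^3$. So we can translate the sets $K_v$ independently to make them pairwise disjoint.

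Translate the two foliations at $v$ together with $K_v$. These instructions are compatible. A side whose line is not rational has only one irrational endpoint, by hypothesis, and the foliations of all other sides are translation invariant. From now on, $P(m)$ and $Z_v$ refer to the translated foliations.

*Step 3: rational vertices.* Let $v$ be a rational vertex, and choose $q\in\mathbb N$ with $qv\in\mathbb Z^2$. By Lemma 8.1(ii), the leaves of both foliations at $v$ are invariant under translation by $(q,qv)$. So all orbits of $(1,Z_v)$ in $\mathbb T^3$ are closed, with period $q$.

The union of those orbits that meet a given compact set $K$ is a Lipschitz image of $K\times[0,q]$. It has measure zero if $K$ has upper box dimension at most one. Treating the rational vertices in turn, we can therefore choose closed orbits $K_v$ that are disjoint from all previously chosen sets.

*Step 4: the flow.* Choose a smooth partition of unity $\{\chi_v\}$ on $\mathbb T^3$, indexed by all vertices, with $\chi_v=1$ on $K_v$. The field
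$$Z=\sum_v\chi_vZ_v$$
is Lipschitz, and $Z(m)\in P(m)$ for all $m$. The time-one map $f$ of $\dot z=Z(t,z)$ is a bi-Lipschitz element of $\mathcal G$.

Along each leaf of $\mathcal F_i$, the Lipschitz field $(1,Z)$ is tangent or points to the negative side. The closed negative side of the leaf is therefore forward invariant. Lemma 8.1(i) gives
$$\langle\nu_i,f^n(z)-z\rangle\le n\alpha_i+C$$
for all $z$ and all $n\ge0$. Hence $\rho(f)\subset P$.

On $K_v$ the field $Z$ equals $Z_v$. So $K_v$ is invariant, and (8.1) gives $v\in\rho(f)$. By convexity, $\rho(f)=P$. This completes the proof of Theorem 2.4. $\square$

## 9. Remarks and future steps

### 9.1. Lines without rational points

We have not determined which segments of type (C) are rotation sets. Theorem 2.1 and Proposition 7.1 apply to them, including Avila's example. The arguments of Section 7 do not, because they need a rational direction, a rational point on the line, or an adjacent side in order to show that the functions $\theta_v$ are of Lebesgue type.

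### 9.2. Regularity

The obstructions hold for all homeomorphisms, and hence in every smoothness class. The examples of Section 8 are only bi-Lipschitz, and we do not claim that they preserve area. It would be interesting to know whether a polygon with an irrational vertex can be the rotation set of a $C^\infty$ diffeomorphism.

### 9.3. Other surfaces

Proposition 7.1 uses little beyond the continuity of winding numbers. The abelian fundamental group matters mainly in Section 5, where time is exchanged with a covering translation. A substitute for that step is the main missing ingredient in higher genus.
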